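\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Davenport--Heilbronn problem for Epstein zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} Davenport and Heilbronn proved in 1936 that the Epstein zeta function of an integral binary form of fundamental discriminant and class number greater than one vanishes in its half-plane of absolute convergence. We treat every positive definite real quadratic form in $n\geq2$ variables. Such zeros always exist if the form is irrational or if $n$ is odd. Up to similarity, only finitely many forms have no such zeros, and the dimensions in which they occur are exactly $2,4,8,12$ and $16$. Consequently, the Riemann hypothesis is false for every Epstein zeta function in $n\geq2$ variables, apart from those of the thirteen binary forms of class number one. For these it is equivalent to the Riemann hypothesis for the corresponding quadratic fields.

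\tableofcontents

\section{Introduction}

Throughout, a \emph{form} is a positive definite quadratic form $Q$ with real coefficients in $n\geq2$ variables. We put $k=n/2$ and $\C_\sigma=\{s\in\C:\Re s>\sigma\}$. The Epstein zeta function
$$\zeta_Q(s)=\sum_{x\in\Z^n\setminus\{0\}}Q(x)^{-s}$$
converges absolutely in $\C_k$. It continues meromorphically to $\C$, and a functional equation relates it to the zeta function of the dual form at $k-s$. We say that $\zeta_Q$ satisfies the Riemann hypothesis if all its non-real zeros lie on the line $\Re s=n/4$. The following problem goes back to the work of Potter and Titchmarsh \cite{PT} and of Davenport and Heilbronn \cite{DH} on binary forms.

\vskip2mm
\noindent\textbf{Davenport--Heilbronn Problem:} \emph{for which $Q$ is $\zeta_Q$ free of zeros in $\C_k$, and for which $Q$ can it satisfy the Riemann hypothesis?}
\vskip2mm

Call $Q$ and $Q'$ \emph{similar} if $Q'(x)=cQ(\gamma x)$ with $c>0$ and $\gamma\in\mathrm{GL}_n(\Z)$. The zeros of $\zeta_Q$ depend only on the similarity class. A form is \emph{integral} if its coefficients are integers, and \emph{primitive} if moreover they have no common factor. A form which is not similar to an integral one is \emph{irrational}.

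Davenport and Heilbronn found zeros in $\C_1$ for integral binary forms of fundamental discriminant and class number greater than one. The zeros for these forms have since been studied in detail \cite{BM,Le,GL,La}. For general forms, the known results need additional assumptions. Bateman and Grosswald \cite{BG} found real zeros for binary forms with a small minimum. Steuding \cite{St} showed that the zeros are in general distributed asymmetrically about the critical line. Nakamura and Pa\'nkowski \cite{NP1,NP2} treated certain integral forms in higher dimensions, and in particular found zeros in $\C_k$ for the sum of six squares and for the Leech lattice. Str\"ombergsson and S\"odergren \cite[Proposition 1]{SS} proved that zeros in $\C_k$ exist for \emph{almost every} form in each dimension. Their proof uses the multiplicative independence of the values of a generic form. To our knowledge, no earlier result covers all irrational forms, even for $n=2$, or all integral forms of a given odd dimension.

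Our first theorem needs no assumption on the form. Zeros are counted with multiplicity, $T$ is large, and implied constants may depend on $Q$.

\begin{thm}\label{RH}
Suppose that $Q$ is not similar to a primitive binary form whose discriminant $D$ is one of the $13$ numbers
\begin{equation}\label{list}
-3,\ -4,\ -7,\ -8,\ -11,\ -12,\ -16,\ -19,\ -27,\ -28,\ -43,\ -67,\ -163.
\end{equation}
Then $\zeta_Q$ has $\gg T$ zeros with $0<\Im s\leq T$ and $\Re s\neq n/4$. For each of the $13$ excluded classes, the Riemann hypothesis for $\zeta_Q$ is equivalent to that for the Dedekind zeta function of $\Q(\sqrt D)$.
\end{thm}

This follows from the answer to the first half of the problem. Let $\cZ$ be the set of forms $Q$ for which $\zeta_Q$ has no zero in $\C_k$.

\begin{thm}\label{main}
A form belongs to $\cZ$ if and only if it is similar to a primitive form $Q$ of one of the following types:
\begin{itemize}
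\item[(i)] $n=2$, and the discriminant of $Q$ appears in (\ref{list});
\item[(ii)] $n\in\{4,8,12,16\}$, and $\zeta_Q(s)=P(s)\zeta(s)\zeta(s-k+1)$ for a Dirichlet polynomial $P$ with no zero in $\C_k$.
\end{itemize}
The zeta function of any other form has $\gg T$ zeros in $\C_k$ with $0<\Im s\leq T$.
\end{thm}

In particular, the real analytic Eisenstein series $E(z,s)$ of $\mathrm{SL}_2(\Z)$ is zero-free in $\Re s>1$ at exactly thirteen points $z$ of the modular surface.

Write $Q(x)=\frac12x^{\mathsf T}Ax$ with $A$ symmetric, and put $\Delta=\det A$. Let $\phi$ be Euler's function and $B_k$ the $k$-th Bernoulli number. We do not tabulate the forms of type (ii), but the next theorem confines them to an explicit finite set.

\begin{thm}\label{finite}
If $Q$ is of type (ii), then $\Delta=d^2$ for a positive integer $d$ with $\phi(d)\leq k/|B_k|\leq252$. Hence $\cZ$ consists of finitely many similarity classes, all dimensions taken together. Each of the dimensions $2,4,8,12,16$ occurs.
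\end{thm}

The main part of the proof concerns the two cases in which no expression for $\zeta_Q$ as a finite sum of Euler products is available.

\begin{thm}\label{irr}
If $Q$ is irrational, then for every $\ve>0$ the function $\zeta_Q$ has $\gg_\ve T$ zeros with $k<\Re s<k+\ve$ and $0<\Im s\leq T$.
\end{thm}

\begin{thm}\label{odd}
If $Q$ is integral and $n$ is odd, then $Q\notin\cZ$.
\end{thm}

Our plan comes from the solution of the rational Kozlov completeness problem by Dan and Guo \cite{DG}. They use the absence of zeros in the half-plane of absolute convergence as a rigidity property. It passes to the Bohr lift on the polydisk, and by a theorem of Saias and Weingartner \cite{SW} it forces the series to be a Dirichlet polynomial times a single $L$-function. The polynomial is then computed from finite data, and an inequality involving $\phi$ leaves finitely many intervals. Sections 6 and 7 carry out this plan for integral forms of even dimension. The factorization criterion used there (Theorem \ref{crit1}) is a variant of results in \cite{SW,BT,Ri,NP2}.

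For Theorems \ref{irr} and \ref{odd} we need a substitute for that criterion. We twist $\zeta_Q$ by a character for which the residue at $s=k$ is very small but not zero. The twisted function then has a zero close to its pole. This is a classical mechanism, familiar from the theory of exceptional zeros and from Montgomery's work on partial sums of $\zeta(s)$ \cite{Mo}. A second twist, built from finitely many large primes, rotates the residue and hardly changes the constant term, so it moves the zero into $\C_k$. For irrational $Q$ the first character comes from a second embedding of the coefficient field into $\C$. For odd $n$ it is a Legendre symbol. No independence of the values of $Q$ is used. Thus algebraic and transcendental coefficients are treated together, unlike in the classical work on the Hurwitz zeta function \cite{DH,Ca1}.

Section 2 collects known facts, and Section 3 proves the two criteria. Theorems \ref{irr} and \ref{odd} are proved in Sections 4 and 5, and Theorems \ref{RH}--\ref{finite} in Section 8.

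\section{Preliminaries}

We write $|x|=Q(x)^{1/2}$ for $x\in\R^n$, and $\omega$ for the volume of $\{|x|\leq1\}$. Sums over $x$ run over $\Z^n$. An irrational form is always scaled so that its minimum on $\Z^n\setminus\{0\}$ is $1$, and any other form is scaled to be primitive. So $|x|\geq1$ for nonzero $x\in\Z^n$. The field generated by the coefficients of $Q$ is denoted by $K$.

\subsection{Some elements from number theory}

We use the classical values
\begin{equation}\label{values}
\zeta_Q(0)=-1,\qquad \operatorname*{Res}_{s=k}\zeta_Q(s)=\frac{(2\pi)^k}{\Gamma(k)\sqrt\Delta}.
\end{equation}
If $h$ is a function on $\Z^n$ which is periodic mod $L$, we write $\langle h\rangle$ for its mean. When $|h|\leq1$, a tiling by cubes of side $L$ gives
\begin{equation}\label{count}
\sum_{0<|x|\leq U}h(x)=\langle h\rangle\,\omega U^n+O(LU^{n-1}),\qquad U\geq1.
\end{equation}
For integral $Q$ let $r(m)=\sharp\{x\in\Z^n:Q(x)=m\}$. Diagonalizing $Q$ over $\Q$, fixing all but two variables and using the divisor bound, one gets
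\begin{equation}\label{rm}
r(m)\ll_\ve m^{k-1+\ve}.
\end{equation}
The Legendre--Jacobi symbol is written $(m\mid q)$.

\begin{lem}[{\cite[Section 6.2]{LN}}]\label{ff}
Let $F$ be a nonzero quadratic form in $n$ variables over $\mathbb F_p$, and let $\rho$ be the rank of the bilinear form $F(x+y)-F(x)-F(y)$.
\begin{itemize}
\item[(1)] $F$ has $p^{n-1}(1+(p-1)g)$ zeros, where either $g=0$, or $\rho$ is even and positive and $g=\pm p^{-\rho/2}$.
\item[(2)] If $p$ and $n$ are odd and $\rho=n$, then $F(x)=b$ has $p^{n-1}\pm(b\mid p)p^{(n-1)/2}$ solutions, with a sign independent of $b$.
\end{itemize}
\end{lem}

\begin{lem}[{Heath-Brown \cite[Corollary 2]{HB}}]\label{HB}
If $\psi$ runs over the real primitive characters of conductor at most $N$, then for all complex $c_m$,
$$\sum_\psi\Big|\sum_{m\leq M}c_m\psi(m)\Big|^2\ll_\ve(MN)^\ve(M+N)\sum_{\substack{m,m'\leq M\\ mm'=\square}}|c_mc_{m'}|.$$
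\end{lem}

For integral $Q$ and even $n$, the theta series of $Q$ is a modular form of weight $k$ on $\Gamma_0(\Delta)$ with a character. Hecke's decomposition into Eisenstein series and a cusp form, together with the mean square bound for cusp form coefficients, gives the following (see \cite[Chapters 5 and 10]{Iw} and \cite[Theorems 4.5.2 and 4.6.2]{DS}).

\begin{lem}\label{Hecke}
Let $Q$ be integral and let $n\geq4$ be even. Then
$$\zeta_Q(s)=\sum_\psi P_\psi(s)L(s-k+1,\psi)L(s,\psi^*)+G(s).$$
Here $\psi$ runs over finitely many distinct primitive Dirichlet characters, and $\psi^*$ is a primitive character with $\psi(-1)\psi^*(-1)=(-1)^k$. Each $P_\psi$ is a nonzero Dirichlet polynomial supported on the divisors of $\Delta$, and $G$ is a Dirichlet series converging absolutely in $\C_{(k+1)/2}$.
\end{lem}

The next lemma is the embedding theorem of Cassels \cite{Ca2}. We need the divergence of $\sum1/p$, so we recall his argument in the Appendix.

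\begin{lem}\label{Cassels}
Let $K'$ be a finitely generated extension of $\Q$, and let $\Sigma\subset K'\setminus\{0\}$ be finite. There is a set of primes $p$ with $\sum1/p=\infty$, for each of which some embedding $\iota_p:K'\to\Q_p$ maps $\Sigma$ into $\Z_p^\times$.
\end{lem}

\subsection{Twists and some preparatory results on zeros}

Let $D(s)=\sum_jc_j\lambda_j^{-s}$ converge absolutely in $\C_{\sigma_0}$, where $0<\lambda_1<\lambda_2<\cdots$ and $c_1\neq0$. For a bounded function $\chi$ put
$$D(s,\chi)=\sum_jc_j\chi(\lambda_j)\lambda_j^{-s}.$$
If $\chi(\lambda_1)\neq0$, this function is not identically zero, because its first term dominates as $s\to+\infty$. The following lemma is due to Bohr, and it already underlies \cite{DH}.

\begin{lem}\label{Bohr}
Let $\chi$ be a homomorphism from the group generated by the $\lambda_j$ to the unit circle. If $D(s,\chi)$ has a zero in an open vertical strip contained in $\C_{\sigma_0}$, then $D$ has $\gg T$ zeros in that strip with $0<\Im s\leq T$.
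\end{lem}
\begin{proof}
Take a closed disk in the strip, centered at the zero, with $|D(s,\chi)|\geq\eta>0$ on its boundary. Take $J$ such that $\sum_{j>J}|c_j\lambda_j^{-s}|<\eta/4$ on the disk. The group generated by $\lambda_1,\dots,\lambda_J$ is free abelian, and the logarithms of a basis are linearly independent over $\Q$. By the Kronecker--Weyl theorem, $\lambda_j^{-it}$ is as close as we wish to $\chi(\lambda_j)$ for all $j\leq J$, on a set of $t>0$ of positive lower density. For these $t$ we have $|D(s+it)-D(s,\chi)|<\eta$ on the disk, and Rouch\'e's theorem applies.
\end{proof}

For ordinary Dirichlet series one may also move inside the polydisk. The next lemma is a version of one in \cite[Subsection 2.2]{DG} that does not require a constant term.

\begin{lem}\label{disk}
Suppose that the $\lambda_j$ are integers and that $D$ has no zero in $\C_{\sigma_0}$. If $\chi$ is completely multiplicative, $|\chi|\leq1$ and $|\chi(\lambda_1)|=1$, then $D(s,\chi)$ has no zero in $\C_{\sigma_0}$.
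\end{lem}
\begin{proof}
First suppose that $|\chi(p)|<1$ for only finitely many primes, and use induction on their number. If there are none, apply Lemma \ref{Bohr}. Otherwise take such a prime $p$, so that $p\nmid\lambda_1$. Let $\chi_z$ be obtained from $\chi$ by changing the value at $p$ to $z$. The function $D(s,\chi_z)$ is continuous for $|z|\leq1$, $s\in\C_{\sigma_0}$, and holomorphic in $|z|<1$. By induction it does not vanish for $|z|=1$. So the number of its zeros in $|z|<1$ is independent of $s$. For large real $s$ the first term dominates, and this number is $0$.

In general, replace $\chi(p)$ by $1$ for $p>y$, let $y\to\infty$, and apply Hurwitz's theorem.
\end{proof}

A \emph{unitary twist} is any homomorphism from $K^\times$ to the unit circle; no continuity is required. A \emph{twist} is either a unitary twist or, when $Q$ is integral, a function $\chi$ as in Lemma \ref{disk} for $D=\zeta_Q$. The product of a twist and a unitary twist is a twist. By the two lemmas, if $Q\in\cZ$ then $\zeta_Q(s,\chi)$ has no zero in $\C_k$ for any twist $\chi$.

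\section{Some criteria}

We give two criteria for the existence of zeros. The first is used for integral forms of even dimension, and the second for all other forms.

\subsection{A criterion for sums of Euler products}

\begin{thm}\label{crit1}
Let $h\geq1$, and let $L_j(s)=\sum_ma_j(m)m^{-s}$ $(1\leq j\leq h)$ have multiplicative coefficients with $a_j(m)\ll_\ve m^\ve$ and $a_j(p)\ll1$. Assume that there are $\gamma_j>0$ with
\begin{equation}\label{orth}
\sum_p\frac{a_i(p)\overline{a_j(p)}}{p^\sigma}=(\gamma_j\delta_{ij}+o(1))\log\frac1{\sigma-1},\qquad\sigma\to1^+.
\end{equation}
Let $P_1,\dots,P_h$ be nonzero Dirichlet polynomials, and let $G$ be an ordinary Dirichlet series whose abscissa of absolute convergence is less than $1$. If $F=\sum_jP_jL_j+G$ has no zero in $\C_1$, then $h=1$ and $G=0$.
\end{thm}
\begin{proof}
For a Dirichlet series $D$, let $D^y$ be the subseries over the integers with no prime factor greater than $y$. Choose $y$ larger than the index of the first nonzero coefficient of $F$, and so large that $P_j^y=P_j$ for all $j$ and that $G^y\neq0$ unless $G=0$. The functions $P_jL_j^y$ and $G^y$ are holomorphic near $\Re s=1$. Hence we can fix $t\in\R$ such that
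$$c_j=(P_jL_j^y)(1+it)\neq0\quad(1\leq j\leq h),$$
and such that $c_0=G^y(1+it)$ is nonzero unless $G=0$.

Put $\Lambda=\log\frac1{\sigma-1}$. For $w\in\C^h$ define a completely multiplicative function $\chi=\chi_{\sigma,w}$ by
$$\chi(p)=p^{-it}\quad(p\leq y),\qquad\chi(p)=\frac1\Lambda\sum_{j=1}^h\frac{w_j\overline{a_j(p)}}{\gamma_j}\quad(p>y).$$
Let $w$ range over a fixed ball. Then $\chi(p)=O(1/\Lambda)$ for $p>y$. So for $\sigma$ close to $1$, the function $w\mapsto F(\sigma,\chi)$ is holomorphic on the ball, and by Lemma \ref{disk} it has no zero there. By (\ref{orth}), as $\sigma\to1^+$,
$$L_j(\sigma,\chi)=L_j^y(\sigma+it)\prod_{p>y}\Big(1+\frac{a_j(p)\chi(p)}{p^\sigma}+O(\Lambda^{-2}p^{-3/2})\Big)\longrightarrow L_j^y(1+it)e^{w_j}.$$
Also $G(\sigma,\chi)\to c_0$, by dominated convergence. Both limits are uniform on the ball. By Hurwitz's theorem, the nonconstant function $c_0+\sum_{j=1}^hc_je^{w_j}$ has no zero in any ball. This is possible only if $h=1$ and $c_0=0$.
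\end{proof}

\subsection{A criterion via small residues}

For a twist $\chi$ put
$$S(U,\chi)=\sum_{0<|x|\leq U}\chi(Q(x)),\qquad H(U,\chi)=\sum_{0<|x|\leq U}\frac{\chi(Q(x))}{|x|^n}.$$
Call a unitary twist $f$ \emph{regular} if there are $M(f)\in\C$, $\delta>0$ and a finite set of primes with the following property. For every $U\geq1$ there is a function $f_U$ on $\Z^n$ with $|f_U|\leq1$, periodic modulo an integer $L\leq U^{1/2}$ composed of these primes, such that
\begin{equation}\label{regular}
\sum_{0<|x|\leq U}|f(Q(x))-f_U(x)|\ll_fU^{n-\delta},\qquad\langle f_U\rangle=M(f)+O_f(U^{-\delta}).
\end{equation}

\begin{thm}\label{crit2}
Suppose that for every large $N$ we are given a random pair $(\chi,a)$, where $\chi$ is a twist and $a$ is a complex number which is almost surely nonzero. Assume the following.
\begin{itemize}
\item[(1)] For every regular $f$ there is $\delta>0$ such that, for all sufficiently large $N$ and all the pairs $(\chi,a)$,
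$$S(U,f\chi)=M(f)aU^n+O_f(NU^{n-\delta}),\qquad U\geq1.$$
\item[(2)] $\E|a|^2\ll N^{-1/4}$.
\item[(3)] There is $c>0$ such that $\liminf_{N\to\infty}\E|H(Y,\chi)|^2\geq c$ for all large $Y$.
\item[(4)] There is a function $\epsilon(Y)$, tending to $0$ as $Y\to\infty$, such that for every unitary twist $f$ and all $Y\geq2$, $\kappa\geq1$,
$$\limsup_{N\to\infty}\E|H(N^\kappa,f\chi)-H(Y,f\chi)|^2\leq\epsilon(Y).$$
\end{itemize}
Then $Q\notin\cZ$. If all the $\chi$ are unitary, then for every $\ve>0$ the function $\zeta_Q$ has $\gg_\ve T$ zeros with $k<\Re s<k+\ve$ and $0<\Im s\leq T$.
\end{thm}

The proof uses two lemmas. The first locates the zero near the pole.

\begin{lem}\label{pole}
Fix $C\geq1$ and $0<\delta<1$, and let $N$ be sufficiently large. Let $\chi$ be a twist, let $a\in\C$, and put $H=H(N^{4/\delta},\chi)$. Assume that
$$|S(U,\chi)-aU^n|\leq CNU^{n-\delta}\qquad(U\geq1),$$
$$0<|a|\leq C(\log N)^{-3},\qquad|H|\geq1/C,\qquad|\arg(-a/H)|\leq\pi/3.$$
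Then $\zeta_Q(s,\chi)$ has a zero $s\in\C_k$ with $|s-k|\ll(\log N)^{-3}$.
\end{lem}
\begin{proof}
Put $V=N^{4/\delta}$ and $R(U)=S(U,\chi)-aU^n$. For $\Re z>0$, partial summation gives
$$\zeta_Q(k+\tfrac z2,\chi)=\sum_{0<|x|\leq V}\frac{\chi(Q(x))}{|x|^{n+z}}+\frac{naV^{-z}}z-\frac{R(V)}{V^{n+z}}+(n+z)\int_V^\infty\frac{R(U)}{U^{n+z+1}}\,dU.$$
This continues the left side to $\Re z>-\delta$. For $|z|\leq\delta/2$ the last two terms are $O(NV^{-\delta/2})=O(1/N)$. For $|z|\leq1/\log N$ the first term is $H+O(|z|\log^2N)$.

Substitute $z=-naw/H$ with $|w|\leq2$, so that $|z|\ll(\log N)^{-3}$. Then
$$\frac z{na}\,\zeta_Q(k+\tfrac z2,\chi)=1-w+O\Big(\frac1{\log N}\Big),$$
and the left side is holomorphic in $w$. By Rouch\'e's theorem it vanishes at some $w=1+O(1/\log N)$. The assumption on $\arg(-a/H)$ gives $\Re z>0$ at this point.
\end{proof}

The second lemma supplies the rotation.

\begin{lem}\label{rotate}
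For every $Y\geq1$ and $\alpha\in\R$ there is a regular twist $f$ such that $f(Q(x))=1$ for all $x\in\Z^n$ with $0<|x|\leq Y$, and
$$0<|M(f)|\leq1,\qquad|\arg(M(f)e^{-i\alpha})|\leq\pi/24.$$
\end{lem}
\begin{proof}
Apply Lemma \ref{Cassels} to $K'=K(\sqrt{-\Delta})$. Let $\Sigma$ consist of $2$, $\sqrt{-\Delta}$, the nonzero coefficients of $Q$, and the values $Q(x)$ with $x\in\Z^n$, $0<|x|\leq Y$. Each prime $p$ obtained is odd. The form $Q_p=\iota_p(Q)$ has coefficients in $\Z_p$ and is nondegenerate mod $p$. If $n=2$, it splits mod $p$ into two linear factors, since its discriminant $\iota_p(-\Delta)$ is a square.

Let $\mu_p(j)$ be the Haar measure of $\{x\in\Z_p^n:v_p(Q_p(x))\geq j\}$. Put $\beta=2$ if $n=2$, and $\beta=1$ otherwise. Then
\begin{equation}\label{mu}
\mu_p(1)=\frac\beta p+O(p^{-2}),\qquad\mu_p(2)\leq p^{-n}+\frac{\mu_p(1)}p,\qquad\mu_p(j)\leq2p^{-j/2}.
\end{equation}
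The first relation follows from the splitting if $n=2$, and from Lemma \ref{ff} (1) if $n\geq3$. The second holds because the origin is the only singular zero mod $p$. For the third, diagonalize $Q_p$ over $\Z_p$ and note that a congruence $u^2\equiv b\pmod{p^j}$ has at most $2p^{j/2}$ solutions. By (\ref{mu}),
$$E_p:=\int_{\Z_p^n}i^{\,v_p(Q_p(x))}\,dx=1+\frac{(i-1)\beta}p+O(p^{-2}).$$
For large $p$ we thus have $E_p\neq0$ and $\arg E_p=\beta/p+O(p^{-2})$. These arguments tend to $0$ and their sum diverges. So there is a finite nonempty set $\mathcal S$ of such primes for which $\sum_{p\in\mathcal S}\arg E_p$ is within $\pi/24$ of $\alpha$ modulo $2\pi$. Define
$$f(\lambda)=\prod_{p\in\mathcal S}i^{\,v_p(\iota_p\lambda)},\qquad M(f)=\prod_{p\in\mathcal S}E_p.$$

Only regularity remains to be checked. Let $\Pi$ be the product of the primes in $\mathcal S$. Given $U$, take $j\geq0$ with $\Pi^j\leq U^{1/2}<\Pi^{j+1}$, and put
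$$L=\Pi^j,\qquad f_U(x)=\prod_{p\in\mathcal S}i^{\,\min(j,\,v_p(Q_p(x)))}.$$
By (\ref{mu}), $\sum_{p\in\mathcal S}\mu_p(j)\ll_f2^{-j/2}\ll_fU^{-\delta}$ for some $\delta>0$. Now $f_U(x)=f(Q(x))$ outside a union of residue classes mod $L$ of at most this density, and each class contains $O((U/L)^n)$ points with $|x|\leq U$. This gives the first part of (\ref{regular}). The second part follows from the same bound and the Chinese remainder theorem.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{crit2}.}
Fix $Y$ so large that (3) holds and $400\,\epsilon(Y)<c/4$. For $j=0,1,2,3$ let $f_j$ be given by Lemma \ref{rotate} with $\alpha=j\pi/2$. Choose $\delta\in(0,1)$ so that (1) holds for all four $f_j$. Put
$$H_0=H(Y,\chi)=H(Y,f_j\chi),\qquad R_j=H(N^{4/\delta},f_j\chi)-H_0.$$
By (2), (3) and (4), for all large $N$,
$$\E\Big(|H_0|^2-100\sum_{j=0}^3|R_j|^2-(\log N)^6|a|^2\Big)>\frac c2.$$
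Hence there is a pair $(\chi,a)$ with
$$|H_0|^2\geq\frac c2,\qquad\max_j|R_j|\leq\frac{|H_0|}{10},\qquad0<|a|\leq\frac{|H_0|}{(\log N)^3}.$$
Note that $|H_0|\leq H(Y,1)$, which does not depend on $N$. Choose $j$ with $|\arg(-i^ja/H_0)|\leq\pi/4$. Then
$$\Big|\arg\frac{-M(f_j)a}{H_0+R_j}\Big|\leq\frac\pi4+\frac\pi{24}+\arcsin\frac1{10}<\frac\pi3.$$
So Lemma \ref{pole} applies to the twist $f_j\chi$ and the number $M(f_j)a$, with $C$ independent of $N$. For large $N$ it gives a zero of $\zeta_Q(s,f_j\chi)$ with $k<\Re s<k+\ve$. Lemmas \ref{Bohr} and \ref{disk} finish the proof.
\hfill$\square$

\section{The case of irrational forms}

Let $Q$ be irrational, and choose $x_1\in\Z^n$ with $Q(x_1)=1$. The field $K$ is finitely generated and differs from $\Q$. So there is an embedding $\tau:K\to\C$ other than the inclusion. Let $Q^\tau$ be the complex quadratic form obtained by applying $\tau$ to the coefficients of $Q$. For $x\in\R^n$ put
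$$W(x)=|Q^\tau(x)|^2,\qquad\Phi(x)=\log\frac{W(x)}{Q(x)^2},\qquad I(t)=\int_{|x|\leq1}e^{it\Phi(x)}\,dx.$$
Then $W$ is a real quartic form, and $\Phi$ is homogeneous of degree $0$. The function $\Phi$ is finite almost everywhere and at every nonzero integer point, and $\Phi(x_1)=0$. For real $t$ we shall use the unitary twist
\begin{equation}\label{chit}
\chi_t(\lambda)=\big|\tau(\lambda)/\lambda\big|^{2it},\qquad\text{for which}\qquad\chi_t(Q(x))=e^{it\Phi(x)}.
\end{equation}

\subsection{Preparatory lemmas}

\begin{lem}\label{sublevel}
Let $F=(1-u)W-uQ^2$ with $0\leq u\leq1$. For $\eta>0$ and $U\geq1$, the set $\{x\in\R^n:|x|\leq U,\ |F(x)|\leq\eta U^4\}$ has volume $O(\eta^{1/4}U^n)$ and contains $O((\eta^{1/4}+U^{-1})U^n)$ integer points, uniformly in $u$.

For $0<\eta\leq1$ the same bounds hold for $\{x:0<|x|\leq U,\ |\Phi(x)-b|\leq\eta\}$, uniformly in $b\in\R$.
\end{lem}
\begin{proof}
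We first show that $W$ is not proportional to $Q^2$. Otherwise $Q^\tau$ divides $Q^2$ as a complex polynomial. Since $Q^\tau$ has rank $n\geq2$, it is squarefree, so it is proportional to $Q$. Evaluation at $x_1$ gives $Q^\tau=Q$, contrary to the choice of $\tau$.

Thus the forms $F$ make up a compact set of nonzero quartic forms. So there are $c>0$ and finitely many primitive integer vectors such that each $F$ satisfies $|F(v)|\geq c$ at one of these vectors $v$. Complete $v$ to a basis of $\Z^n$. In the new coordinates the ball $|x|\leq U$ lies in a box of side $O(U)$. With the last $n-1$ coordinates fixed, $F$ is a quartic polynomial in the first, with leading coefficient $F(v)$. The inequality $|F|\leq\eta U^4$ forces that coordinate to lie within $(\eta/c)^{1/4}U$ of one of the four complex roots. This proves both bounds.

Finally, $|\Phi(x)-b|\leq\eta\leq1$ implies $|W(x)-e^bQ(x)^2|\leq2\eta e^bQ(x)^2$. Divide by $1+e^b$ and take $u=e^b/(1+e^b)$.
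\end{proof}

\begin{lem}\label{equi}
Let $h$ be periodic mod $L$, with $|h|\leq1$ and $L\leq U$. Then for real $t$,
$$\sum_{0<|x|\leq U}h(x)e^{it\Phi(x)}=\langle h\rangle I(t)U^n+O\big((1+|t|)(L/U)^{1/5}U^n\big).$$
\end{lem}
\begin{proof}
Put $\eta=L/U$, and tile $\R^n$ by the cubes $L(m+[0,1)^n)$, $m\in\Z^n$. Call a cube good if it lies in the ball $|x|\leq U$ and $W\geq\eta^{4/5}U^4$ on it. On any cube inside the ball, $W$ and $Q^2$ vary by $O(\eta U^4)$. So a cube which meets the ball and is not good either meets the boundary or satisfies $W\ll\eta^{4/5}U^4$ throughout. By Lemma \ref{sublevel} with $u=0$, such cubes have total volume $O(\eta^{1/5}U^n)$. The number of integer points in them equals this volume.

Since $Q^2\gg W$, the function $\Phi$ varies by $O(\eta^{1/5})$ on a good cube. The sum over such a cube therefore differs from $\langle h\rangle$ times the integral of $e^{it\Phi}$ over it by $O(|t|\eta^{1/5}L^n)$. Sum over the cubes and use the homogeneity of $\Phi$.
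\end{proof}

\subsection{Proof of Theorem \ref{irr}}

Choose $t$ uniformly at random in $[0,N]$. We apply Theorem \ref{crit2} to the pair $(\chi_t,I(t))$.

The function $\Phi$ is bounded above. On the unit ball we have $\Phi\geq\log W$, so by Lemma \ref{sublevel} the part of the ball where $\Phi<-b$ has volume $O(e^{-b/4})$. Hence $I$ is holomorphic for $|\Im t|<1/4$. As $I(0)=\omega$, we have $I(t)\neq0$ for almost every real $t$.

Condition (1) follows from (\ref{regular}), (\ref{chit}) and Lemma \ref{equi} with $h=f_U$. For (3), observe that as $N\to\infty$,
$$\E H(Y,\chi_t)\longrightarrow\sum_{\substack{0<|x|\leq Y\\ \Phi(x)=0}}|x|^{-n}\geq|x_1|^{-n}=1.$$

For (2) and (4) we use the following inequality, valid for every finite complex measure $\nu$ on $\R$:
\begin{equation}\label{Fejer}
\frac1N\int_0^N\Big|\int e^{itb}\,d\nu(b)\Big|^2dt\ll(|\nu|\times|\nu|)\{(b,b'):|b-b'|\leq1/N\}.
\end{equation}
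To obtain it, majorize the indicator function of $[0,N]$ by a constant times $\big(\frac{\sin(t/2N)}{t/2N}\big)^2$. The Fourier transform of this function is $O(N)$ and vanishes outside $[-1/N,1/N]$.

By (\ref{Fejer}) and the volume bound in Lemma \ref{sublevel}, we get $\E|I(t)|^2\ll N^{-1/4}$, which is (2). Again by (\ref{Fejer}), the expectation in (4) is
$$\ll\sum_{\substack{Y<|x|\leq|y|\leq N^\kappa\\|\Phi(x)-\Phi(y)|\leq1/N}}|x|^{-n}|y|^{-n}.$$
Split the sum into the ranges $U/2<|y|\leq U$, where $U=2^jY\leq2N^\kappa$ and $j\geq1$. For fixed $x$, Lemma \ref{sublevel} bounds the sum of $|y|^{-n}$ over one range by $O(N^{-1/4}+U^{-1})$. The sum of $|x|^{-n}$ over $0<|x|\leq U$ is $O(\log U)$. The total is therefore
$$\ll\kappa^2N^{-1/4}\log^2N+Y^{-1}\log Y,$$
with a constant depending only on $Q$ and $\tau$. This proves (4). The twists $\chi_t$ are unitary, so Theorem \ref{irr} follows.
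\hfill$\square$

\section{The case of odd $n$}

\noindent\textbf{Proof of Theorem \ref{odd}.}
Choose a prime $q$ uniformly at random in $(N,2N]$, and put
$$\chi(m)=(m\mid q),\qquad a=\frac\omega{q^n}\sum_{x\bmod q}(Q(x)\mid q).$$
For large $N$ the prime $q$ divides neither $2\Delta$ nor the minimum of $Q$. So $\chi$ is a twist, and Lemma \ref{ff} (2) gives
$$a=\pm\,\omega(q-1)q^{-(n+1)/2}.$$
Since $n\geq3$, we have $0<|a|\leq\omega/N$. This gives condition (2) of Theorem \ref{crit2}.

Let $f$ be regular. For large $N$ the prime $q$ does not divide the period $L$ of any $f_U$. Then $f_U(x)\chi(Q(x))$ is periodic mod $qL$ and has mean $\langle f_U\rangle a/\omega$. As $qL\leq2NU^{1/2}$, condition (1) follows from (\ref{count}) and (\ref{regular}).

Put $b(m)=r(m)m^{-k}$, so that $H(U,f\chi)=\sum_{m\leq U^2}b(m)f(m)(m\mid q)$ for every unitary twist $f$. By (\ref{rm}) we have $b(m)\ll m^{-1+\ve}$. Writing $mm'=l^2$ and using the divisor bound, we get
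\begin{equation}\label{squares}
\sum_{\substack{m,m'>M\\ mm'=\square}}b(m)b(m')\ll_\ve\sum_{l>M}l^{-2+\ve}\ll_\ve M^{-1+\ve}.
\end{equation}
If $l$ is not a square, then $q\mapsto(l\mid q)$ agrees on odd positive integers with a nonprincipal character mod $4l$. By the Siegel--Walfisz theorem,
\begin{equation}\label{SiegelW}
\E(l\mid q)=\mathbf 1_{l=\square}+O\big((\log N)^{-10}\big),\qquad1\leq l\leq(\log N)^8.
\end{equation}
Hence $\E|H(Y,\chi)|^2$ tends to the sum of $b(m)b(m')$ over $m,m'\leq Y^2$ with $mm'=\square$. For large $Y$ this is at least $b(m_1)^2$, where $m_1$ is the minimum of $Q$. This is (3).

For (4), split the sum over $Y^2<m\leq N^{2\kappa}$ into three parts and estimate the mean square of each.

\vskip1mm
\noindent\textbf{Part 1.} $Y^2<m\leq(\log N)^4$. By (\ref{squares}) and (\ref{SiegelW}), the mean square is $O(Y^{-1})+o(1)$.

\vskip1mm
\noindent\textbf{Part 2.} $(\log N)^4<m\leq N^{1/4}$. By positivity we may extend the sum over $q$ to all odd positive integers up to $2N$. We then expand the square. A pair with $mm'\neq\square$ gives a character sum of size at most $4mm'$. By (\ref{squares}), the mean square is
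$$\ll\frac{\log N}N\big(N(\log N)^{-3}+N^{1/2+\ve}\big)=o(1).$$

\vskip1mm
\noindent\textbf{Part 3.} $N^{1/4}<m\leq N^{2\kappa}$. Divide this range into $O(\kappa\log N)$ dyadic pieces. By Lemma \ref{HB} and (\ref{squares}), a piece contained in $(M,2M]$ has mean square
$$\ll_{\ve,\kappa}N^{-1+\ve}(M+N)M^{-1}\ll N^{-1/4+\ve}.$$
By the Cauchy--Schwarz inequality, this part also contributes $o(1)$.

\vskip1mm
Thus (4) holds with $\epsilon(Y)\ll1/Y$, and Theorem \ref{crit2} gives $Q\notin\cZ$.
\hfill$\square$

\section{The case $n=2$}

For fundamental discriminants, the first statement below is the theorem of \cite{DH}. We include a proof that covers all discriminants.

\begin{prop}\label{binary}
Let $Q$ be a primitive binary form of discriminant $D$. Then $Q\in\cZ$ if and only if $D$ appears in (\ref{list}). In that case $\zeta_Q$ is the Dedekind zeta function of $\Q(\sqrt D)$ times a Dirichlet polynomial with no zero off the line $\Re s=\frac12$.
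\end{prop}
\begin{proof}
We use the theory of the quadratic order $\cO$ of discriminant $D$, as in \cite[Sections 7--9]{Cox}. Let $h$ be its class number and $w$ its number of units. Then $r(m)/w$ is the number of invertible ideals of norm $m$ in a certain class $\mathfrak c$. For a character $\xi$ of the class group, let $a_\xi(m)$ be the sum of $\xi(\mathfrak a)$ over the invertible ideals of norm $m$. This function is multiplicative and $O(m^\ve)$, and conjugation of ideals gives $a_\xi=a_{\bar\xi}$. With $L_\xi(s)=\sum_ma_\xi(m)m^{-s}$ we have
$$\zeta_Q(s)=\frac wh\sum_\xi\overline{\xi(\mathfrak c)}L_\xi(s).$$
Moreover, with $\mathfrak p$ running over the prime ideals prime to $D$,
$$\sum_p\frac{a_\xi(p)\overline{a_\eta(p)}}{p^\sigma}=\sum_{\mathfrak p}\frac{(\xi\eta)(\mathfrak p)+(\xi\bar\eta)(\mathfrak p)}{(\mathrm N\mathfrak p)^\sigma}+O(1).$$
By Chebotarev's theorem for the ring class field, (\ref{orth}) holds if we take one $L_\xi$ from each set $\{\xi,\bar\xi\}$. The total coefficient of this $L_\xi$ is a nonzero multiple of $\Re\xi(\mathfrak c)$.

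Suppose $h>1$. Then some nontrivial $\xi$ has $\Re\xi(\mathfrak c)\neq0$: take $\xi$ of order $2$ if $h$ is even, and any nontrivial $\xi$ if $h$ is odd. The trivial character also has a nonzero coefficient, so Theorem \ref{crit1} gives $Q\notin\cZ$.

By the Heegner--Baker--Stark theorem \cite[Theorem 7.30]{Cox}, $h=1$ exactly for the discriminants (\ref{list}). Put $F=\Q(\sqrt D)$. For the nine fundamental discriminants, $\zeta_Q=w\zeta_F$. For the other four, the conductor of $\cO$ is a prime $p$, and
\begin{equation}\label{four}
\zeta_Q(s)=2(1-ep^{-s}+p^{1-2s})\zeta_F(s),
\end{equation}
where $e\in\{0,1,2\}$ is the number of ideals of norm $p$ in the ring of integers of $F$. This classical identity is verified in the Appendix. As $e^2<4p$, both roots of $1-eX+pX^2$ have modulus $p^{-1/2}$. This completes the proof.
\end{proof}

\section{The case of even $n\geq4$}

In this section $Q$ is primitive and $k\geq2$ is an integer.

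\begin{prop}\label{even}
If $Q\in\cZ$, then $Q$ is of type (ii) in Theorem \ref{main}, and $\Delta=d^2$ with $\phi(d)\leq k/|B_k|$.
\end{prop}

We first determine the characters in Lemma \ref{Hecke}, and then study the Dirichlet polynomial one prime at a time.

\subsection{Preparatory lemmas}

\begin{lem}\label{shape}
If $Q\in\cZ$, then $k$ is even and $\zeta_Q(s)=P(s)\zeta(s)\zeta(s-k+1)$, where $P$ is a Dirichlet polynomial with even integer coefficients supported on the divisors of $\Delta$. Moreover $\Delta=d^2$ for a positive integer $d$, and
\begin{equation}\label{P0Pk}
P(0)=-\frac{2k}{B_k},\qquad P(k)=\frac{2k}{|B_k|\,d}.
\end{equation}
\end{lem}
\begin{proof}
The sum in Lemma \ref{Hecke} is nonempty, because $\zeta_Q$ has a pole at $k>(k+1)/2$. Replace $s$ by $s+k-1$. The $p$-th coefficient of $L(s,\psi)L(s+k-1,\psi^*)$ is $\psi(p)+O(1/p)$, so (\ref{orth}) holds by Dirichlet's theorem. Theorem \ref{crit1} gives
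$$\zeta_Q(s)=P(s)L(s-k+1,\psi)L(s,\psi^*)$$
for a single $\psi$. The pole at $k$ forces $\psi=1$. By (\ref{values}),
$$P(0)\zeta(1-k)L(0,\psi^*)=-1.$$
Since $\zeta(1-k)\neq0$, the integer $k$ is even, and so $\psi^*$ is even. Since $L(0,\psi^*)\neq0$, we get $\psi^*=1$. The values $\zeta(0)=-\frac12$ and $\zeta(1-k)=-B_k/k$ now give $P(0)$.

All $r(m)$ with $m\geq1$ are even, and $1/(\zeta(s)\zeta(s-k+1))$ has integer coefficients. So the coefficients of $P$ are even integers. Finally, compare residues at $k$, using (\ref{values}) and $\zeta(k)=(2\pi)^k|B_k|/(2\cdot k!)$. This gives $P(k)=2k/(|B_k|\sqrt\Delta)$. As $P(k)$ is rational, $\Delta$ is a square.
\end{proof}

For a prime $p\mid d$, let $g_p$ be the number $g$ of Lemma \ref{ff} (1) for $Q$ mod $p$. This reduction is nonzero because $Q$ is primitive, and its bilinear form is degenerate because $p\mid\Delta$. So
\begin{equation}\label{gp}
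g_p=0,\qquad\text{or}\qquad g_p=\pm p^{-j}\ \text{ with }1\leq j<k.
\end{equation}

\begin{lem}\label{local}
In Lemma \ref{shape} we have $P(s)=c\prod_{p\mid d}P_p(p^{-s})$, where $c$ is an even integer, $P_p\in\Z[X]$, and
\begin{equation}\label{localeq}
(1-p^{-k})P_p(0)=(1-g_p)P_p(p^{-k}).
\end{equation}
\end{lem}
\begin{proof}
Let $R$ be the Bohr lift of $P$, that is, the polynomial with $P(s)=R((p^{-s})_{p\mid d})$. Given numbers $z_p\in[0,1)$ for $p\mid d$, let $\chi$ be completely multiplicative with $\chi(p)=z_p$ for $p\mid d$ and $\chi(p)=1$ otherwise. The function $x\mapsto\chi(Q(x))$ is a uniform limit of periodic functions. Its mean is $\prod_{p\mid d}I_p(z_p)$, where
$$I_p(z)=\int_{\Z_p^n}z^{v_p(Q(x))}\,dx\qquad(0^0=1)$$
is Igusa's local zeta function. By (\ref{count}) and partial summation, $\zeta_Q(s,\chi)/\zeta_Q(s)$ tends to this mean as $s\to k^+$. We can also compute the limit by twisting each factor in Lemma \ref{shape}. Comparing the two results, we obtain
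$$R\big((z_pp^{-k})_{p\mid d}\big)=P(k)\prod_{p\mid d}J_p(z_p),\qquad J_p(z)=I_p(z)\frac{(1-zp^{-1})(1-zp^{-k})}{(1-p^{-1})(1-p^{-k})}.$$
By continuity this holds for all $z_p\in[0,1]$, and $J_p(1)=1$. Setting all variables but one equal to $1$ shows that $J_p$ is a polynomial with rational coefficients.

Let $P_p$ be a primitive integer polynomial proportional to $J_p(p^kX)$. Then $R$ is a constant $c$ times the product of the $P_p$. By Gauss's lemma $|c|$ is the content of $R$, so $c$ is an even integer. Finally $I_p(0)=(1-p^{-1})(1-g_p)$ by Lemma \ref{ff} (1). Hence $J_p(0)=(1-g_p)/(1-p^{-k})$, which gives (\ref{localeq}).
\end{proof}

\subsection{Proof of Proposition \ref{even}}

The constant term of $P$ is $r(1)$. By (\ref{localeq}),
$$r(1)=P(k)\prod_{p\mid d}\frac{1-g_p}{1-p^{-k}}.$$
This number is positive, so it is at least $2$. By (\ref{gp}), each factor in the product is at most $(1+p^{-1})/(1-p^{-2})=p/(p-1)$. Together with (\ref{P0Pk}), this gives $\phi(d)\leq k/|B_k|$.

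Next, $C:=k/B_k=-P(0)/2$ is a nonzero integer. For $k=2,4,\dots,16$ the values of $k/B_k$ are
$$12,\quad-120,\quad252,\quad-240,\quad132,\quad-\frac{32760}{691},\quad12,\quad-\frac{8160}{3617}.$$
For $k\geq18$ we have $|k/B_k|=(2\pi)^k/(2\Gamma(k)\zeta(k))<1$. Hence $k\in\{2,4,6,8,10,14\}$. The polynomial $P$ has no zero in $\C_k$ because $Q\in\cZ$, so it remains to exclude $k=10$ and $k=14$.

Assume that $k$ is one of these two numbers, so that $C=132$ or $C=12$. Let $p\mid d$. By Lemma \ref{local} at $s=0$, the integer $P_p(1)$ divides $C$. Reducing (\ref{localeq}) modulo $p^k-1$ in $\Z[1/p]$, we get $(1-g_p)P_p(1)\equiv0$. By (\ref{gp}), it follows that
$$p^k-1\mid Cu,\qquad\text{where }u=1\text{ or }u=p^j\mp1\text{ with }1\leq j<k.$$
We claim that $\gcd(p^k-1,u)\leq p^{k/2}+1$. This is clear if $u=1$ or $j=k/2$. Otherwise $k\nmid2j$, and the gcd divides $p^{\gcd(k,2j)}-1\leq p^{k/2}-1$. The claim gives $p^{k/2}-1\leq C$, and so $p=2$.

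Thus $d$ is a power of $2$, possibly $1$, and $P$ is a polynomial in $2^{-s}$ with integer coefficients. Let $\ell=2^{k/2}-1$. This is the prime $31$ or $127$, and it does not divide $2C$. We have $P(k)\equiv P(0)\pmod\ell$. By (\ref{P0Pk}) this reads $2C/d\equiv-2C$, that is, $d\equiv-1\pmod\ell$. But $2$ has odd order modulo $\ell$, so no power of $2$ is congruent to $-1$. This contradiction completes the proof.
\hfill$\square$

\begin{exam}\label{examples}
Type (ii) occurs in each of the four dimensions. In the table, a root lattice stands for the form given by half the squared length.
$$\begin{array}{c|c|c}
n&Q&P(s)\\ \hline
4&x_1^2+x_2^2+x_3^2+x_4^2&8(1-4^{1-s})\\
8&E_8&240\\
12&D_4\oplus D_4\oplus D_4&72(1-2^{3-s})\\
16&E_8\oplus E_8&480
\end{array}$$
The first line is Jacobi's theorem. The second and fourth hold because the spaces of modular forms of level $1$ and weights $4$ and $8$ are one-dimensional. In the third, the theta series lies in the two-dimensional space $M_6(\Gamma_0(2))$. This space is spanned by $\mathcal E(z)$ and $\mathcal E(2z)$, where $\mathcal E(z)=1-504\sum_{m\geq1}\sigma_5(m)e^{2\pi imz}$. Since $r(1)=72$, the theta series is $-\frac17\mathcal E(z)+\frac87\mathcal E(2z)$. None of the four polynomials $P$ vanishes in $\C_k$.
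\end{exam}

\section{Proofs of Theorems \ref{RH}--\ref{finite}}

\noindent\textbf{Proof of Theorem \ref{main}.}
Let $Q\in\cZ$. By Theorems \ref{irr} and \ref{odd}, $Q$ is similar to a primitive form and $n$ is even. By Propositions \ref{binary} and \ref{even}, this form is of type (i) or (ii). Conversely, forms of type (i) lie in $\cZ$ by Proposition \ref{binary}. Forms of type (ii) lie in $\cZ$ because $\zeta(s)\zeta(s-k+1)$ has no zero in $\C_k$. The last assertion follows from Lemma \ref{Bohr} with $\chi=1$.
\hfill$\square$

\vskip2mm
\noindent\textbf{Proof of Theorem \ref{finite}.}
The bound on $\phi(d)$ is contained in Proposition \ref{even}. It leaves finitely many values of $\Delta$. By Hermite's theorem, there are only finitely many classes of integral forms with given $n$ and $\Delta$. Proposition \ref{binary} and Example \ref{examples} show that all five dimensions occur.
\hfill$\square$

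\vskip2mm
\noindent\textbf{Proof of Theorem \ref{RH}.}
If $Q\notin\cZ$, Theorem \ref{main} supplies $\gg T$ zeros with $\Re s>n/2$. If $Q$ is similar to a form of type (ii), then every non-real zero of $\zeta(s)$ is a zero of $\zeta_Q$, and it has $\Re s<1\leq n/4$. There are $\gg T$ of these up to height $T$. The remaining forms are those of type (i), and Proposition \ref{binary} gives the stated equivalence.
\hfill$\square$

\appendix
\section*{Appendix}

Here we prove Lemma \ref{Cassels} and the identity (\ref{four}).

\vskip2mm
\noindent\textbf{Proof of Lemma \ref{Cassels}.}
Write $K'=\Q(\mathbf t,\vartheta)$, where $\mathbf t=(t_1,\dots,t_r)$ is a transcendence basis, possibly empty, and $\vartheta$ is integral over $\Z[\mathbf t]$. The minimal polynomial $F(\mathbf t,X)$ of $\vartheta$ is monic with coefficients in $\Z[\mathbf t]$. Choose a nonzero $g\in\Z[\mathbf t]$, divisible by the discriminant of $F$, such that the elements of $\Sigma$ and their inverses lie in $g^{-1}\Z[\mathbf t,\vartheta]$. Choose $\mathbf b\in\Z^r$ with $g(\mathbf b)\neq0$.

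Consider the primes $p\nmid g(\mathbf b)$ which split completely in the splitting field of $F(\mathbf b,X)$. They have positive Dirichlet density, so $\sum1/p=\infty$. For such $p$, the polynomial $F(\mathbf b,X)$ has a simple root mod $p$. As $\Z_p$ is uncountable, there are algebraically independent elements $t_i'\in b_i+p\Z_p$. By Hensel's lemma, $F(\mathbf t',X)$ has a root $\vartheta'\in\Z_p$. The embedding $\mathbf t\mapsto\mathbf t'$, $\vartheta\mapsto\vartheta'$ sends $g$ to a unit. It therefore sends the elements of $\Sigma$ and their inverses into $\Z_p$.
\hfill$\square$

\vskip2mm
\noindent\textbf{Proof of (\ref{four}).}
Let $\cO_F$ be the ring of integers of $F$, and $w_F$ its number of units. For $D=-12,-16,-27,-28$, the triple $(p,e,w_F)$ is
$$(2,0,6),\quad(2,1,4),\quad(3,1,6),\quad(2,2,2),$$
respectively. In each case $e+w_F/2=p+1$, and $Q$ is equivalent to the norm form of $\cO=\Z+p\cO_F$.

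There are $p+1$ subgroups of index $p$ in $\cO_F$. Of these, $e$ are ideals, and they are principal. Since $\cO^\times=\{\pm1\}$, the others are the $w_F/2$ lattices $u\cO$ with $u\in\cO_F^\times/\{\pm1\}$. An element of $p\cO_F$ lies in all $p+1$ subgroups, and any other element of $\cO_F$ lies in exactly one. Summing $|\alpha|^{-2s}$, with the usual complex modulus, over the nonzero elements $\alpha$ of each subgroup, we get
$$e\,p^{-s}w_F\zeta_F(s)+\frac{w_F}2\zeta_Q(s)=(1+p^{1-2s})\,w_F\zeta_F(s).$$
This is (\ref{four}).
\hfill$\square$

\end{document}
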